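\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}

\begin{document}
\title{Finite Quotients of Higher Rank Affine Buildings\\ are Topological Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ramanujan complexes are known to yield bounded degree topological expanders after their top cells are discarded, provided that the residue field is large. Gromov suggested that the $2$-dimensional Ramanujan complexes are topological expanders as they stand, and Lubotzky asked the same in every dimension.

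We prove this with no restriction on the field and no Ramanujan hypothesis. For each $d\ge 2$ there is $c(d)>0$ such that every finite quotient of every thick, locally finite, irreducible affine building of dimension $d$ has the $c(d)$-topological overlapping property for maps to $\R^d$.

The proof has two new parts. First, the expansion of small cochains already implies topological overlap, without a cofilling inequality in the top degree. Second, small cochains of degree less than $d$ expand at every thickness and for all abelian coefficients. The latter also gives linear lower bounds on the cohomological systoles of all these quotients.
\end{abstract}

\tableofcontents

\section{Introduction}

Among the $d$-simplices spanned by $n$ points of $\R^d$, a fixed positive proportion have a point in common. This was shown by Boros and F\"uredi~\cite{BF} in the plane and by B\'ar\'any~\cite{Ba} in general. Gromov~\cite{Gr} discovered that the simplices may be bent arbitrarily, and turned the phenomenon into a notion of expansion.

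\begin{definition}
A finite pure $d$-dimensional simplicial complex $X$ has the {\em $c$-topological overlapping property} if for every continuous $f:X\to\R^d$ some point lies in the images of at least a $c$-fraction of the $d$-cells. Complexes sharing one such $c>0$ form a family of {\em topological expanders}.
\end{definition}

Gromov asked for arbitrarily large examples of bounded degree, and proposed the $2$-dimensional Ramanujan complexes over a fixed local field~\cite[p.~422]{Gr}. He proved the overlap for maps of bounded multiplicity on each face. For maps that are affine on faces, and for a large residue field, it was proved by Fox, Gromov, Lafforgue, Naor and Pach~\cite{FGLNP}, and by Evra~\cite{Ev} for other types of buildings.

The existence question was answered with a different family, by Kaufman, Kazhdan and Lubotzky for $d=2$ and by Evra and Kaufman for all $d$.

\begin{thm}[\cite{KKL,EK}]\label{thm:known}
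Let $d\ge2$ and let $q$ be a prime power that is large in terms of $d$. The $d$-skeleta of the $(d+1)$-dimensional Ramanujan complexes over $\F_q((t))$ are bounded degree topological expanders.
\end{thm}

Dikstein and Dinur~\cite{DD} made the overlap constant independent of $q$. Bounded degree coboundary expanders over $\F_2$, which are in particular topological expanders, have since been constructed by Chapman and Lubotzky~\cite{CL} in dimension two and in the preprint~\cite{OAI} in higher dimensions. These too are skeleta of complexes of larger dimension. Whether Ramanujan complexes are themselves topological expanders is raised in~\cite{KKL} and in Lubotzky's survey~\cite[Section 3]{Lu}. To our knowledge it was not known for any $d\ge2$ and any $q$.

Throughout, a {\em building quotient} of dimension $d$ is a finite simplicial complex $X$ with a simplicial covering map $\B\to X$, where $\B$ is a thick, locally finite, irreducible affine building of dimension $d$. For example, $\B$ may be the Bruhat--Tits building of a simple group of rank $d$ over a non-archimedean local field, and $X=\Gamma\backslash\B$ for a cocompact lattice $\Gamma$ whose non-trivial elements move every vertex by at least three edges. Exotic buildings are allowed, and $\Gamma$ need not preserve types.

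\begin{thm}\label{thm:main}
For every $d\ge2$ there is $c(d)>0$ such that every building quotient of dimension $d$ has the $c(d)$-topological overlapping property.
\end{thm}

\begin{cor}
For every $d\ge2$ and every non-archimedean local field $F$, the Ramanujan complexes covered by the building of $PGL_{d+1}(F)$, partite or not, are bounded degree topological expanders.
\end{cor}

One may take $F=\F_2((t))$ and the explicit complexes of~\cite{LSV}. Then each $(d-1)$-cell lies in just three $d$-cells, and for $d=2$ each vertex has $14$ neighbors. Unlike the skeleta in Theorem~\ref{thm:known}, these complexes are aspherical.

To describe the proof we need the usual norm on cochains. Let $X$ be finite and pure of dimension $d$, and let $X(k)$ be its set of $k$-cells. For $\sigma\in X(k)$ put
\[
\wt(\sigma)=\frac{|\{x\in X(d):\sigma\subseteq x\}|}{\binom{d+1}{k+1}|X(d)|}.
\]
For an abelian group $A$ and $\alpha\in C^k(X,A)$, let $\|\alpha\|=\sum_{\sigma\in\supp\alpha}\wt(\sigma)$. We write $\delta$ for the coboundary map and set $C^{-1}(X,A)=0$.

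\begin{definition}\label{def:sse}
Let $0<\eta\le1\le K$. We call $X$ an {\em $(\eta,K)$-small set expander over $A$} if, for every $0\le k\le d-1$ and every $\alpha\in C^k(X,A)$ with $\|\alpha\|\le\eta$, there is $\gamma\in C^{k-1}(X,A)$ such that
\[
\|\gamma\|\le K\|\alpha\|\qquad\text{and}\qquad\|\alpha-\delta\gamma\|\le K\|\delta\alpha\| .
\]
\end{definition}

Gromov's criterion, in the form given by Dotterrer, Kaufman and Wagner~\cite{DKW}, requires every small coboundary of degree $d$ to have a small primitive. This does not come out of Definition~\ref{def:sse}, which is why Theorem~\ref{thm:known} loses a dimension. We show that the requirement can be dropped.

\begin{thm}\label{thm:criterion}
Let $X$ be a $d$-dimensional $(\eta,K)$-small set expander over $\F_2$, and let $1\le m\le d$. For every continuous map from the $m$-skeleton of $X$ to $\R^m$, there is a point such that the $m$-cells whose images contain it have total weight at least $\eta\,(2^{d+1}K)^{-(d+1)}$.
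\end{thm}

The reason is that the coboundaries to be filled are indexed by the points of $\R^m$. They vanish far away, and a small primitive can be carried from one point to the next. Our main technical result is the following isoperimetric inequality.

\begin{thm}\label{thm:iso}
For every $d\ge2$ there are $\eta$ and $K$, depending only on $d$, such that every building quotient of dimension $d$ is an $(\eta,K)$-small set expander over every abelian group.
\end{thm}

For large thickness, inequalities of this kind are due to~\cite{KKL,EK}, to Kaufman and Mass~\cite{KM} for general coefficients, and to~\cite{DD} with constants independent of the degree. Those arguments need the links to be very good spectral expanders, so they do not apply to small fields. At bounded thickness we work instead at a large scale $R$. We move the $k$-skeleton by a random map, made of geodesic cones, to distance about $R$ from its position. The image of a cell meets only polynomially many chambers, while averages over spheres of radius $R$ mix exponentially fast. The local lemma then allows almost all cells to avoid the support of a small cochain. A related use of deformations of small sets, with a different method, appears in the work of Fr\k{a}czyk and Lowe~\cite{FL} on octonionic hyperbolic manifolds.

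Theorem~\ref{thm:iso} also removes the assumption on the residue field from the known systolic and cofilling inequalities.

\begin{cor}\label{cor:syst}
Let $X$ be a building quotient of dimension $d\ge2$, let $A$ be an abelian group, and let $\eta,K$ be as in Theorem~\ref{thm:iso}.
\begin{enumerate}
\item For $1\le k\le d-1$, a cocycle representing a non-zero class in $H^k(X,A)$ has norm greater than $\eta$.
\item For $1\le k\le d-1$, every coboundary $\beta$ of degree $k$ has a primitive of norm at most $\max(K,1/\eta)\|\beta\|$.
\item If a coboundary $\beta$ of degree $d$ has a primitive of norm at most $\eta$, then it has one of norm at most $K\|\beta\|$.
\end{enumerate}
\end{cor}

We do not prove (3) without its hypothesis on the primitive; see Section~\ref{sec:last}.

Section~\ref{sec:cochains} sets up cochains and a notion of minimality. Section~\ref{sec:buildings} collects what we need about buildings. In Section~\ref{sec:overlap} we prove Theorem~\ref{thm:criterion} and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:syst} from Theorem~\ref{thm:iso}. The proof of Theorem~\ref{thm:iso} occupies Section~\ref{sec:bounded} (bounded thickness) and Section~\ref{sec:large} (large thickness). Section~\ref{sec:last} discusses the hypotheses and the remaining conjecture.

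\section{Cochains and minimality}\label{sec:cochains}

In this section $X$ is any finite pure $d$-dimensional complex. Its $d$-cells are also called {\em chambers}.

\subsection{Norms and links}

Choose a uniform chamber and a uniform ordering $(v_0,\dots,v_d)$ of its vertices. Then $\{v_0,\dots,v_k\}$ has distribution $\wt$. In particular, the fraction of chambers that contain a cell of $\supp\alpha$ is at most $2^{d+1}\|\alpha\|$.

The link $X_\tau$ of $\tau\in X(j)$ has its own weights. If $\rho\in X_\tau$ and $\tau\cup\rho\in X(m)$, then
\begin{equation}\label{eq:weights}
\wt(\tau\cup\rho)=\tbinom{m+1}{j+1}\wt(\tau)\wt_{X_\tau}(\rho).
\end{equation}
On links we use augmented cochains, so $C^{-1}(X_\tau,A)=A$ and the empty cell has weight $1$. After ordering $\tau=(v_0,\dots,v_j)$, a cochain $\alpha\in C^k(X,A)$ with $k\ge j$ induces $\alpha_\tau\in C^{k-j-1}(X_\tau,A)$ by $\alpha_\tau(\rho)=\alpha(\tau,\rho)$. We have
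\begin{equation}\label{eq:localize}
\delta\alpha(\tau,\rho)=\sum_{i=0}^j(-1)^i\alpha(\tau\setminus v_i,\rho)+(-1)^{j+1}\delta(\alpha_\tau)(\rho).
\end{equation}

\subsection{Minimality with a penalty}

The next notion is a variant of the approximate local minimality of~\cite{DD}.

\begin{definition}
Let $\zeta>0$. A cochain $\alpha\in C^k(X,A)$ is {\em $\zeta$-minimal} if $\|\alpha\|\le\|\alpha-\delta\gamma\|+\zeta\|\gamma\|$ for all $\gamma\in C^{k-1}(X,A)$.
\end{definition}

\begin{lemma}\label{lem:minimal}
Suppose that every $\zeta$-minimal cochain $\alpha$ of degree at most $d-1$ with $\|\alpha\|\le\eta$ satisfies $\|\alpha\|\le K\|\delta\alpha\|$. Then $X$ is an $(\eta,\max(K,1/\zeta))$-small set expander over $A$.
\end{lemma}

\begin{proof}
Let $\|\alpha\|\le\eta$. Choose $\gamma$ minimizing $\|\alpha-\delta\gamma\|+\zeta\|\gamma\|$, which takes finitely many values. Comparison with $\gamma=0$ gives $\|\gamma\|\le\|\alpha\|/\zeta$ and $\|\alpha-\delta\gamma\|\le\eta$. By the triangle inequality $\alpha-\delta\gamma$ is $\zeta$-minimal. Hence its norm is at most $K\|\delta\alpha\|$.
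\end{proof}

\section{Buildings and their quotients}\label{sec:buildings}

Let $X=\Gamma\backslash\B$ be a building quotient of dimension $d\ge2$, where $\Gamma$ is the deck group. Let $(W,S)$ be the type of $\B$, so $|S|=d+1$. There are finitely many types in each dimension. The letter $C$ denotes positive constants, which may change from line to line and which depend only on $d$ unless stated otherwise.

\subsection{Galleries and geodesics}

We use the following standard facts. See~\cite{AB} for (B2) and (B3), \cite{Pa} for (B1), and~\cite[Section 6.5]{BCN} for (B4). Write $\bw(x,y)\in W$ for the Weyl distance between chambers and $\ell(x,y)=\ell(\bw(x,y))$ for their gallery distance.

\begin{enumerate}
\item[(B1)] For $s\in S$ there is $q_s\ge2$ such that every chamber is $s$-adjacent to exactly $q_s$ others. If $w=s_1\cdots s_n$ is reduced, the {\em Weyl sphere} $\{y:\bw(x,y)=w\}$ has $q_w=q_{s_1}\cdots q_{s_n}$ elements. The operators $T_wf(x)=q_w^{-1}\sum_{\bw(x,y)=w}f(y)$ satisfy $T_w=T_{s_1}\cdots T_{s_n}$. The number of $y$ with $\bw(x,y)=u$ and $\bw(y,z)=v$ depends only on $u$, $v$ and $\bw(x,z)$.

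\item[(B2)] Let $[x,y]$ be the set of chambers on minimal galleries from $x$ to $y$. Then $z\in[x,y]$ if and only if $\ell(uv)=\ell(u)+\ell(v)$ for $u=\bw(x,z)$ and $v=\bw(z,y)$. In any apartment containing $x$ and $y$, the union of the closed chambers of $[x,y]$ is the intersection of the half-apartments containing both. For a chamber $x$ and a cell $\rho$, the chamber containing $\rho$ that is nearest to $x$ lies in $[x,y]$ for every chamber $y\supseteq\rho$. All this holds in spherical buildings too.

\item[(B3)] The building $\B$ has a CAT(0) metric $|\cdot\,,\cdot|$ in which apartments are Euclidean, chambers have diameter $1$, and retractions onto apartments are $1$-Lipschitz. Automorphisms are isometries, and they permute Weyl spheres preserving $\ell$. For $R\ge1$, the number of $w$ with $\ell(w)\le R$ lies between $R^d/C$ and $CR^d$.

\item[(B4)] An $\{s,t\}$-residue is a generalized $m$-gon with $m=m_{st}\in\{2,3,4,6\}$ and parameters $(a,b)=(q_s,q_t)$. The square of the second singular value of its point--line incidence matrix is $0$, $a$, $a+b$, $a+b+\sqrt{ab}$, respectively. If $m=3$ then $a=b$. If $m\ge3$ then $b\le a^3$, by the inequalities of Higman and Haemers--Roos.
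\end{enumerate}

Since the Coxeter diagram is connected, (B4) gives
\begin{equation}\label{eq:thickness}
\max_s q_s\le(\min_s q_s)^{3^d}.
\end{equation}

Let $V$ be the translation space of the model apartment and $W_0$ the finite group of linear parts of $W$. For points $u,u'\in\B$, the {\em vector distance} $\Theta(u,u')\in V/W_0$ is the class of $u'-u$, computed in a type-preserving chart of any apartment containing both. It is $1$-Lipschitz in $u'$, because it can be computed after applying a retraction centered at a chamber containing $u$. By symmetry it is also $1$-Lipschitz in $u$.

\subsection{Spherical buildings}

The links of $X$ are finite spherical buildings. Their coboundary expansion is due to Gromov~\cite{Gr} and to Lubotzky, Meshulam and Mozes~\cite{LMM}. We repeat their cone argument in a form that needs no group action and bounds the size of the correction.

\begin{lemma}\label{lem:links}
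There is $K_0=K_0(d)$ with the following property. Let $\Lambda$ be the link of a non-empty cell of $X$, and let $-1\le i<n=\dim\Lambda$. For every $\beta\in C^i(\Lambda,A)$ there is $\psi\in C^{i-1}(\Lambda,A)$ with $\|\psi\|\le K_0\|\beta\|$ and $\|\beta-\delta\psi\|\le K_0\|\delta\beta\|$.
\end{lemma}

\begin{proof}
Fix a chamber $x$ of $\Lambda$. For a cell $\rho$, possibly empty, let $y_\rho$ be the chamber containing $\rho$ nearest to $x$, and let $\Lambda_\rho^x$ be the subcomplex spanned by $[x,y_\rho]$. By (B2), $\Lambda_\rho^x$ increases with $\rho$. It is an $n$-sphere, or an intersection of hemispheres with non-empty interior, so its reduced homology vanishes below degree $n$. By induction on $\dim\rho<n$ we can therefore choose integral chains $h_x(\rho)$ in $\Lambda_\rho^x$ with $\partial h_x(\rho)=\rho-h_x(\partial\rho)$. Then $\psi_x=\beta\circ h_x$ satisfies $\beta-\delta\psi_x=(\delta\beta)\circ h_x$.

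Let $x$ and $y$ be independent uniform chambers. By (B1) and (B2), $\Pr(z\in[x,y])$ does not depend on $z$. Also $|[x,y]|\le C$. So $[x,y]$ meets a set of chambers of density $\mu$ with probability at most $C\mu$. If $\rho$ is a face of $y$, then $h_x(\rho)$ is supported on faces of chambers in $[x,y]$. Taking $\rho$ to be a random face of $y$, we get $\E\|\psi_x\|\le C\|\beta\|$ and $\E\|(\delta\beta)\circ h_x\|\le C\|\delta\beta\|$. By Markov's inequality, some $x$ satisfies both bounds with $3C$ in place of $C$.
\end{proof}

\subsection{Averaging operators on the quotient}

Let $\Gamma_0\le\Gamma$ be the type-preserving subgroup, and let $\Omega$ be the finite set of $\Gamma_0$-orbits of chambers, with its uniform probability measure. It projects to the uniform measure on $X(d)$. We identify $L^2(\Omega)$ with the real $\Gamma_0$-invariant functions on the chambers of $\B$, and write $\|\cdot\|_2$ for its norm and for operator norms.

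For $J\subseteq S$ let $P_J$ be the orthogonal projection onto the functions that are constant on $J$-residues. Thus $P_S$ is the mean. For $J\ne S$ the $J$-residues embed in $\Omega$, because $\Gamma$ acts freely, and $P_J$ averages over them. Put $Q_s=1-P_s$ and $c_{st}=\|P_sP_t-P_{\{s,t\}}\|_2$ for $s\ne t$.

The number $c_{st}^2$ is the value listed in (B4) divided by $(a+1)(b+1)$. For $a,b\ge2$ we have
\[
\frac{\sqrt a}{a+1}\le\frac{\sqrt2}3\qquad\text{and}\qquad\frac{a+b}{(a+1)(b+1)}\le\frac49 .
\]
So $c_{st}^2$ is at most $0,\frac29,\frac49,\frac69$ in the four cases. This gives the first of the following bounds, and the second is immediate from (B4):
\begin{equation}\label{eq:angles}
c_{st}\le\frac{\sqrt8}{3}\cos\frac{\pi}{m_{st}},\qquad c_{st}^2\le\frac{3}{\min(q_s,q_t)} .
\end{equation}

The next lemma is Kassabov's angle criterion~\cite{Ka}, applied to affine buildings as in~\cite{GO,Op}.

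\begin{lemma}\label{lem:gap}
Let $\kappa=1-\sqrt8/3$. For all $J\subseteq S$ and $f\in L^2(\Omega)$,
\[
\sum_{s\in J}\|Q_sf\|_2^2\ge\kappa\|f-P_Jf\|_2^2 .
\]
\end{lemma}

\begin{proof}
Put $x_s=\|Q_sf\|_2$. For $s\ne t$, the space splits orthogonally into lines and irreducible planes invariant under $P_s$ and $P_t$. On a line $Q_sQ_t\ge0$. On a plane, $Q_s$ and $Q_t$ project onto lines whose angle has cosine at most $c_{st}$. By Cauchy--Schwarz, $\langle Q_sf,Q_tf\rangle\ge-c_{st}x_sx_t$.

The bilinear form of an affine Coxeter group is positive semidefinite, so $\sum_{s\ne t}\cos(\pi/m_{st})x_sx_t\le\sum_s x_s^2$, with $s,t$ ranging over $J$. For $\Delta=\sum_{s\in J}Q_s$, (\ref{eq:angles}) now gives
\[
\|\Delta f\|_2^2\ge\kappa\sum_{s\in J}x_s^2=\kappa\langle\Delta f,f\rangle .
\]
Thus the non-zero eigenvalues of $\Delta$ are at least $\kappa$. Its kernel is the range of $P_J$.
\end{proof}

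We need two consequences, one for each range of thickness.

\begin{lemma}\label{lem:decay}
There is $\theta=\theta(d)\in(0,1)$ such that $\|T_wf\|_2\le C\theta^{\ell(w)}\|f\|_2$ for all $w\in W$ and all $f\in L^2(\Omega)$ of mean zero.
\end{lemma}

\begin{proof}
Since $T_s=P_s-q_s^{-1}Q_s$ and $q_s\ge2$, the operator $T_s$ preserves the mean and satisfies
\[
\|T_sf\|_2^2\le\|f\|_2^2-\tfrac34\|Q_sf\|_2^2,\qquad \|T_sf-f\|_2\le\tfrac32\|Q_sf\|_2 .
\]
Proper standard parabolic subgroups of $W$ are finite. So there is $N=N(d)$ such that every reduced word $s_N\cdots s_1$ uses all of $S$. For such a word put $f_0=f$, $f_i=T_{s_i}f_{i-1}$ and $a_i=\|Q_{s_i}f_{i-1}\|_2$. Then
\[
\|Q_{s_i}f\|_2\le a_i+\|f-f_{i-1}\|_2\le\tfrac32\sum_ja_j .
\]
By Lemma~\ref{lem:gap},
\[
\kappa\|f\|_2^2\le\tfrac94(d+1)N\sum_ja_j^2\le3(d+1)N\big(\|f\|_2^2-\|f_N\|_2^2\big).
\]
Each block of $N$ letters in a reduced word for $w$ therefore contracts by a fixed factor.
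\end{proof}

\begin{lemma}\label{lem:mixing}
For all $J,J'\subseteq S$ we have $\|P_JP_{J'}-P_{J\cup J'}\|_2\le C(\min_sq_s)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $c=\max c_{st}$, so that $\|P_sP_t-P_tP_s\|_2\le2c$. Consider a product $\Pi=P_{s_1}\cdots P_{s_n}$ with $n\le2d+2$, and let $I$ be its set of letters. For $s\in I$, moving $Q_s$ to the right until it meets $P_s$ shows that $\|Q_s\Pi\|_2\le2nc$. Since $P_I\Pi=P_I$, Lemma~\ref{lem:gap} gives $\|\Pi-P_I\|_2\le Cc$. Apply this to a word listing $J$, a word listing $J'$, and their concatenation, and use (\ref{eq:angles}).
\end{proof}

\section{From small cochains to topological overlap}\label{sec:overlap}

The descending induction below is Gromov's~\cite{Gr,DKW}. The new point is the treatment of the top degree in Step 2.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
All coefficients are in $\F_2$. Put $M=2^{d+1}K$ and $c=\eta M^{-(d+1)}$. Suppose that $f:X^{(m)}\to\R^m$ is continuous and that each point is covered by $m$-cells of total weight less than $c$.

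\smallskip\noindent{\em Step 1: a cochain map with small values.}
The images of cells are compact. So there is $r>0$ such that, for each closed ball of radius $r$, the $m$-cells whose images meet it have total weight less than $c$. Let $Y$ be a cube containing the image of $f$, with a standard (Freudenthal) triangulation of mesh at most $r$. Each vertex of $Y$ has at most $2^{m+1}-2$ neighbors.

Take a simplicial approximation $g$ to $f$ on a subdivision of $X^{(m)}$. Then $g$ is within $r$ of $f$ everywhere. Together with the subdivision chain map, it induces a cochain map
\[
\Phi:C^*(Y)\to C^*(X^{(m)}),\qquad\Phi(\mathbf 1)=\mathbf 1,
\]
where $\mathbf 1$ is the constant $0$-cochain. Let $\tau^*$ be the indicator of a cell $\tau$ of $Y$. If $\Phi\tau^*(\sigma)\ne0$, then $g(\sigma)\supseteq\tau$. So the image under $f$ of every $m$-cell containing $\sigma$ comes within $r$ of a fixed vertex of $\tau$. A random face of a $\wt$-random $m$-cell is again $\wt$-distributed, and hence
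\begin{equation}\label{eq:smallvalues}
\|\Phi\tau^*\|<c\qquad\text{for every cell $\tau$ of $Y$.}
\end{equation}
We will construct linear maps $H:C^k(Y)\to C^{k-1}(X)$, for $k=m,\dots,0$, such that
\begin{equation}\label{eq:nullhomotopy}
\Phi=\delta H+H\delta,\qquad\|H\tau^*\|\le M^{m+1-k}c\quad\text{for }\tau\in Y(k).
\end{equation}

\noindent{\em Step 2: the top degree.}
Call $\tau\in Y(m)$ {\em good} if $\Phi\tau^*$ has a primitive of norm at most $Kc$. By Definition~\ref{def:sse} in degree $m-1$ and by (\ref{eq:smallvalues}), $\tau$ is good as soon as $\Phi\tau^*$ has a primitive of norm at most $\eta$.

If $\tau$ has a facet $\rho$ on the boundary of the cube, then $\tau^*=\delta\rho^*$. So $\Phi\rho^*$ is such a primitive, and $\tau$ is good. Now let $\tau$ be good, with primitive $a$, and let $\tau'$ share a facet $\rho$ with $\tau$. Then $\delta\rho^*=\tau^*+\tau'^*$, so
\[
\Phi\tau'^*=\delta(a+\Phi\rho^*),\qquad\|a+\Phi\rho^*\|\le Kc+c\le\eta .
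\]
Thus $\tau'$ is good, with the same bound $Kc$. It follows that all $m$-cells of $Y$ are good. We let $H\tau^*$ be a primitive of $\Phi\tau^*$ of norm at most $Kc$.

\smallskip\noindent{\em Step 3: the lower degrees.}
Let $k<m$, and suppose that (\ref{eq:nullhomotopy}) holds in degree $k+1$. For $\rho\in Y(k)$ put $z=\Phi\rho^*+H\delta\rho^*$. Then
\[
\delta z=(\Phi+\delta H)\delta\rho^*=H\delta\delta\rho^*=0,\qquad \|z\|\le2^{d+1}M^{m-k}c\le\eta .
\]
By Definition~\ref{def:sse}, $z=\delta\gamma$ with $\|\gamma\|\le K\|z\|\le M^{m+1-k}c$. Set $H\rho^*=\gamma$.

In degree $0$ we have $H=0$, because $C^{-1}(X)=0$. So $\mathbf 1=\Phi\mathbf 1=H\delta\mathbf 1=0$, a contradiction.
\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:iso} and the case $m=d$, as all chambers have the same weight.

\begin{proof}[Proof of Corollary~\ref{cor:syst}]
By Theorem~\ref{thm:iso}, a cocycle $\beta$ of degree at most $d-1$ with $\|\beta\|\le\eta$ has a primitive of norm at most $K\|\beta\|$. This gives (1). It also gives (2), since for $\|\beta\|>\eta$ any primitive has norm at most $1<\|\beta\|/\eta$. For (3), apply Definition~\ref{def:sse} to the given primitive.
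\end{proof}

\section{Expansion of cochains at bounded thickness}\label{sec:bounded}

In this section we assume that $q_s\le\bar q$ for all $s$, and constants may depend on $d$ and $\bar q$. Every non-empty cell then lies in at most $C$ chambers, so $\|\alpha\|$ is within a factor $C$ of $|\supp\alpha|/|X(d)|$.

\begin{proposition}\label{prop:bounded}
There are $\eta_1>0$ and $K_1\ge1$, depending only on $d$ and $\bar q$, with the following property. If $0\le k\le d-1$ and $\alpha\in C^k(X,A)$ has $\|\alpha\|\le\eta_1$, then there is $\gamma\in C^{k-1}(X,A)$ with
\[
\|\gamma\|\le K_1\|\alpha\|,\qquad\|\alpha-\delta\gamma\|\le\tfrac12\|\alpha\|+K_1\|\delta\alpha\| .
\]
\end{proposition}

\subsection{A random map of the skeleton}

Let $R\ge2$ be an integer, to be chosen later. The constants $C$ do not depend on $R$. The group $\Gamma$ acts freely on the non-empty cells of $\B$. So we can choose, $\Gamma$-equivariantly, a chamber $x_\tau\supseteq\tau$ for every such cell $\tau$. Let $o_\tau$ be the barycenter of $x_\tau$.

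For one cell $\tau$ in each orbit, independently, choose $w$ uniformly subject to $\ell(w)\le R$, and then a uniform chamber $y_\tau$ with $\bw(x_\tau,y_\tau)=w$. Extend the choice equivariantly. By (B3), every $y_\tau$ has the distribution just described. The faces of a cell lie in different orbits, since $X$ is simplicial, so their variables are independent. Let $p_\tau$ be the barycenter of $y_\tau$.

Define a continuous equivariant map $\varphi:\B^{(d-1)}\to\B$ by induction on cells. For a vertex put $\varphi(v)=p_v$. Once $\varphi$ is defined on $\partial\tau$, send the segment from the barycenter of $\tau$ to a point $u\in\partial\tau$, at constant speed, onto the geodesic from $p_\tau$ to $\varphi(u)$. The restriction $\varphi|_\tau$ depends only on the $y_\rho$ with $\rho\subseteq\tau$. Balls are convex, so $\varphi(\tau)$ lies within distance $CR$ of $o_\tau$.

We first show that $\varphi$ is likely to move a whole cell far away. This is where we use $\dim\tau<d$.

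\begin{lemma}\label{lem:far}
For every $\epsilon>0$ there are $b>0$ and $R_0$, depending only on $d$ and $\epsilon$, such that for $R\ge R_0$ and every cell $\tau$ of dimension at most $d-1$,
\[
\Pr\big(\dist(o_\tau,\varphi(\tau))<bR\big)\le\epsilon .
\]
\end{lemma}

\begin{proof}
We begin with two observations.

(i) For $0<b\le1$, the image of a $j$-cell is covered by at most $Cb^{-j}$ sets of diameter at most $bR$. This follows by induction on $j$. Cover the image of the boundary by sets of diameter $bR/2$, and cut the cone parameter into intervals of length $b/C$. In a CAT(0) space, points with the same parameter on two geodesics from $p_\tau$ are no further apart than the endpoints.

(ii) For $U\subseteq V$, the probability that $\Theta(o_\tau,p_\tau)$ has a representative in $U$ is at most $CR^{-d}$ times the volume of the $1$-neighborhood of $U$. Indeed, $\Theta(o_\tau,p_\tau)$ is represented by $wo_0-o_0$, where $o_0$ is the barycenter of the fundamental alcove. These vectors are uniformly separated, and $w$ is uniform among at least $R^d/C$ elements.

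We prove the lemma by induction on $j=\dim\tau$, always taking $R\ge1/b$. For $j=0$, (ii) bounds the probability by $Cb^d$.

Let $1\le j\le d-1$, and write $o=o_\tau$ and $p=p_\tau$. For a facet $\tau'$ of $\tau$ we have $|o,o_{\tau'}|\le2$. By induction there is $a\in(0,1)$ such that, for large $R$, with probability at least $1-\epsilon/2$,
\[
\dist(o,\varphi(\partial\tau))\ge aR .
\]
Condition on variables of the proper faces for which this holds, and let $b\le a/4$. By (i) there are at most $Cb^{-(j-1)}$ points $u_i\in\varphi(\partial\tau)$ such that every point of $\varphi(\partial\tau)$ is within $bR$ of one of them. Fix representatives $v_i\in V$ of $\Theta(u_i,o)$. They have length at least $aR$.

Suppose that the geodesic from some $u\in\varphi(\partial\tau)$ to $p$ contains a point $o'$ with $|o,o'|<bR$. Choose $i$ with $|u,u_i|\le bR$. Then $\Theta(u,o')$ has a representative $v$ with $|v-v_i|\le2bR$. In particular $|v|\ge|v_i|/2\ge aR/2$.

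The points $u,o',p$ lie in this order on a segment in an apartment. So $\Theta(o',p)$ is represented by $tv$ for some $t\ge0$ with $t|v|\le CR$. Hence $t\le C/a$ and $t|v_i|\le CR$. Therefore $\Theta(o,p)$ has a representative within distance
\[
bR+2tbR\le CbR/a
\]
of the segment of length $CR$ that starts at $0$ in the direction of $v_i$. This tube does not depend on $p$, and by (ii) it is hit with probability at most $C(b/a)^{d-1}$.

Summing over $i$ and using $j-1\le d-2$, we bound the conditional probability of failure by
\[
Cb^{-(j-1)}(b/a)^{d-1}\le Cb/a^{d-1}.
\]
This is at most $\epsilon/2$ when $b$ is small.
\end{proof}

Next we show that the image of a cell is spread evenly over Weyl spheres. Define sets of chambers by
\[
\cH_v=\{y_v\},\qquad \cH_\tau=\bigcup_{\tau'\text{ facet of }\tau}\ \bigcup_{y'\in\cH_{\tau'}}[y_\tau,y'] .
\]
By (B2) the union of the chambers of $[y,y']$ is convex. So, by induction, the closed chambers in $\cH_\tau$ cover $\varphi(\tau)$. Also by induction, they are all within gallery distance $CR$ of $x_\tau$.

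\begin{lemma}\label{lem:spread}
For every cell $\tau$ of dimension at most $d-1$ and every chamber $z$,
\[
\Pr(z\in\cH_\tau)\le CR^C/q_{\bw(x_\tau,z)} .
\]
\end{lemma}

\begin{proof}
This is clear for vertices. For the inductive step write $x=x_\tau$. Put $m(y)=1/q_{\bw(x,y)}$ if $\ell(x,y)\le CR$, and $m(y)=0$ otherwise.

Replacing $x$ by an adjacent chamber changes $q_{\bw(x,y)}$ by a factor of at most $\bar q$. For a facet $\tau'$ of $\tau$ we have $\ell(x,x_{\tau'})\le C$, as both chambers contain $\tau'$. So by induction $\Pr(y'\in\cH_{\tau'})\le CR^Cm(y')$. Moreover $\Pr(y_\tau=y)\le m(y)$, and $y_\tau$ is independent of $\cH_{\tau'}$. Hence
\[
\Pr(z\in\cH_\tau)\le CR^CG(z),\qquad\text{where}\quad G(z)=\sum_{y,y':\ z\in[y,y']}m(y)m(y').
\]
By (B2),
\[
G(z)=\sum_{u,v:\ \ell(uv)=\ell(u)+\ell(v)}\Big(\sum_{y:\ \bw(y,z)=u}m(y)\Big)\Big(\sum_{y':\ \bw(z,y')=v}m(y')\Big).
\]
By the last assertion of (B1), each inner sum depends on $z$ only through $\bw(x,z)$. So $G$ is constant on the Weyl spheres around $x$.

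Finally, $\sum_ym(y)\le CR^d$. Each relevant $[y,y']$ lies in a ball of radius $CR$ in an apartment, so it has at most $CR^d$ chambers. Thus
\[
q_{\bw(x,z)}G(z)\le\sum_{z'}G(z')\le CR^{3d}.\qedhere
\]
\end{proof}

\subsection{Avoiding the support of a small cochain}

Fix $\alpha\in C^k(X,A)$ with $k\le d-1$, and regard it also as a $\Gamma$-invariant cochain on $\B$. Call a chamber {\em marked} if it contains a cell of $\supp\alpha$. The set $\cM$ of marked chambers has density $\mu\le C\|\alpha\|$ in $\Omega$.

\begin{lemma}\label{lem:avoid}
There are $R$ and $\eta_1>0$, depending only on $d$ and $\bar q$, such that the following holds if $\|\alpha\|\le\eta_1$. For some choice of the $y_\tau$, the cells $\sigma\in X(k)$ whose lifts have $\varphi$-image meeting a closed marked chamber have total weight at most $\|\alpha\|/2$.
\end{lemma}

\begin{proof}
Let $D=D(d,\bar q)$ bound the number of $k$-cells of $X$ that meet a given one. Put $\epsilon=1/(2e(D+1))$, and take $b$ and $R\ge R_0$ as in Lemma~\ref{lem:far}. For $\sigma\in X(k)$, identified with any of its lifts, let $E_\sigma$ be the event that
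\[
\dist(o_\sigma,\varphi(\sigma))<bR,\quad\text{or}\quad\ell(x_\sigma,z)\ge bR-1\ \text{ for some }z\in\cH_\sigma\cap\cM .
\]
By Lemmas~\ref{lem:far} and~\ref{lem:spread}, $\Pr(E_\sigma)\le\epsilon+g(x_\sigma)$, where
\[
g=CR^C\sum_{bR-1\le\ell(w)\le CR}T_w\mathbf 1_{\cM}.
\]
The function $g$ is $\Gamma$-invariant. Lemma~\ref{lem:decay} gives $\|T_w\mathbf 1_{\cM}\|_2\le\mu+C\theta^{\ell(w)}\sqrt\mu$, and so
\[
\|g\|_2^2\le CR^C(\mu+\theta^{2bR})\mu .
\]
Call $\sigma$ {\em exceptional} if $g(x_\sigma)>\epsilon$. Each chamber has boundedly many faces. So by Markov's inequality for $g^2$, the exceptional cells have total weight at most
\[
C\epsilon^{-2}R^C\big(\|\alpha\|+\theta^{2bR}\big)\|\alpha\| .
\]
The number $b$ does not depend on $R$. We can therefore choose first $R$ large, and then $\eta_1$ small, so that this is at most $\|\alpha\|/2$.

For the other cells $\Pr(E_\sigma)\le2\epsilon$. The event $E_\sigma$ is determined by the variables attached to the faces of $\sigma$. It is thus independent of the joint outcome of all $E_{\sigma'}$ with $\sigma'$ disjoint from $\sigma$ in $X$. The Lov\'asz local lemma~\cite[Chapter 5]{AS} says that events of probability at most $1/(e(D+1))$, each mutually independent of all but $D$ others, can be avoided simultaneously. So there is a choice for which $E_\sigma$ fails for every non-exceptional $\sigma$.

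It remains to see that if $E_\sigma$ fails, then $\varphi(\sigma)$ misses every closed marked chamber after the marking is taken one step wider; we arrange this as follows. Run the argument above with $\cM$ replaced by the set $\cM^+$ of all chambers that meet a marked chamber. Its density is still at most $C\|\alpha\|$, so all the estimates are unchanged. Suppose that a point $u\in\varphi(\sigma)$ lies in a closed marked chamber. Choose $z\in\cH_\sigma$ containing $u$. Then $z\in\cM^+$ and $|o_\sigma,u|\le\ell(x_\sigma,z)+1$. If $|o_\sigma,u|<bR$, the first alternative in $E_\sigma$ holds, and otherwise the second does. Hence $\sigma$ is exceptional.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bounded}}

Fix $R$, $\eta_1$ and $\varphi$ as in Lemma~\ref{lem:avoid}. Since $\Gamma$ acts freely and cocompactly, $\varphi$ has an equivariant simplicial approximation on a subdivision of $\B^{(k)}$. It sends each point $u$ into the smallest closed cell containing $\varphi(u)$. We obtain an equivariant, augmentation-preserving chain map $\Phi:C_j(\B,\Z)\to C_j(\B,\Z)$ for $j\le k$. Each $\Phi(\tau)$ is supported on faces of cells whose interiors meet $\varphi(\tau)$.

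If $\alpha(\Phi\sigma)\ne0$, then one of these cells has a face in $\supp\alpha$, so $\varphi(\sigma)$ meets a closed marked chamber. By Lemma~\ref{lem:avoid},
\begin{equation}\label{eq:half}
\|\alpha\circ\Phi\|\le\tfrac12\|\alpha\| .
\end{equation}

Next we construct equivariant maps $h:C_j(\B,\Z)\to C_{j+1}(\B,\Z)$, for $j\le k$, with $\partial h+h\partial=1-\Phi$ and with $h(\tau)$ supported within distance $CR$ of $o_\tau$. Inductively, $\tau-\Phi\tau-h\partial\tau$ is a reduced cycle supported in a ball of radius $CR$ around $o_\tau$. The ball is contractible, so the cycle bounds in the smallest subcomplex containing the ball. We define $h(\tau)$ to be such a filling for one oriented cell in each orbit, and extend equivariantly.

Put $\gamma=\alpha\circ h\in C^{k-1}(X,A)$, with $\gamma=0$ if $k=0$. Then
\[
\alpha-\delta\gamma=\alpha\circ\Phi+(\delta\alpha)\circ h .
\]
The number of cells within distance $CR$ of a given cell of $\B$ is bounded in terms of $d$, $\bar q$ and $R$. So composition with $h$ multiplies the size of the support of a cochain on $X$ by a bounded factor. Thus $\|\gamma\|\le K_1\|\alpha\|$ and $\|(\delta\alpha)\circ h\|\le K_1\|\delta\alpha\|$ for some $K_1=K_1(d,\bar q)$. Together with (\ref{eq:half}), this proves the proposition.\qed

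\begin{cor}\label{cor:bounded}
If $q_s\le\bar q$ for all $s$, then $X$ is an $(\eta_1,4K_1)$-small set expander over every abelian group.
\end{cor}

\begin{proof}
Let $\zeta=1/(4K_1)$. If $\alpha$ is $\zeta$-minimal and $\|\alpha\|\le\eta_1$, Proposition~\ref{prop:bounded} gives
\[
\|\alpha\|\le\tfrac12\|\alpha\|+K_1\|\delta\alpha\|+\tfrac14\|\alpha\| .
\]
Now apply Lemma~\ref{lem:minimal}.
\end{proof}

\section{Expansion of cochains at large thickness}\label{sec:large}

This section is needed only to make the constants independent of the thickness. It adapts the averaging proof, by Dikstein and Dinur~\cite{DD}, of the local-to-global theorem of~\cite{KKL,EK}. We include it in order to cover all types of buildings in the form of Definition~\ref{def:sse}. Constants again depend only on $d$.

\begin{proposition}\label{prop:large}
There are $q_0$, $\eta_2$ and $K_2$, depending only on $d$, such that if $q_s\ge q_0$ for all $s$, then $X$ is an $(\eta_2,K_2)$-small set expander over every abelian group.
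\end{proposition}

\begin{proof}
Let $\zeta=1/(2K_0)$, with $K_0$ as in Lemma~\ref{lem:links}, and let $\alpha\in C^k(X,A)$ be $\zeta$-minimal, with $k\le d-1$. We claim that
\begin{equation}\label{eq:linkexp}
\|\alpha_\tau\|\le2K_0\|\delta(\alpha_\tau)\|\qquad\text{for all }\tau\in X(j),\ 0\le j\le k .
\end{equation}
For $j=k$ this is immediate from Lemma~\ref{lem:links}. For $j<k$, let $\psi$ be given by that lemma for $\beta=\alpha_\tau$. Let $\gamma$ be the $(k-1)$-cochain supported on the cells containing $\tau$ with $\gamma_\tau=(-1)^{j+1}\psi$. Then $\delta\gamma$ is supported on cells containing $\tau$, and $(\delta\gamma)_\tau=\delta\psi$. By $\zeta$-minimality, (\ref{eq:weights}) and $\binom{k}{j+1}\le\binom{k+1}{j+1}$,
\[
\|\alpha_\tau\|\le\|\alpha_\tau-\delta\psi\|+\zeta\|\psi\|\le K_0\|\delta(\alpha_\tau)\|+\tfrac12\|\alpha_\tau\| .
\]
This proves (\ref{eq:linkexp}).

Let $(v_0,\dots,v_d)$ be a random ordered chamber and put $\tau_j=\{v_0,\dots,v_j\}$. Let $f$ be the indicator of $\supp\alpha$. For $-1\le j\le k$ define
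\[
f_j(\tau)=\E\big[f(\tau_k)\mid\tau_j=\tau\big],\qquad e_j=\E\big[f_j(\tau_j)^2\big].
\]
Then $f_j(\tau)=\|\alpha_\tau\|$ for $j\ge0$. Also $e_{-1}=\|\alpha\|^2$ and $e_j\le e_k=\|\alpha\|$.

Let $0\le j\le k$. By (\ref{eq:localize}), if $\delta(\alpha_{\tau_j})$ is non-zero on $\tau_{k+1}\setminus\tau_j$, then $\delta\alpha(\tau_{k+1})\ne0$ or $f(\tau_{k+1}\setminus v_i)=1$ for some $i\le j$. Multiply (\ref{eq:linkexp}) by $f_j(\tau)\le1$ and average over $\tau$. By the symmetry among $v_0,\dots,v_j$,
\begin{equation}\label{eq:ej}
e_j\le2K_0\Big(\|\delta\alpha\|+(j+1)\,\E\big[f_j(\tau_j)f(\tau_{k+1}\setminus v_j)\big]\Big).
\end{equation}

To estimate the last term, sample the ordered chamber as a uniform element of $\Omega$ together with a uniform ordering $(s_0,\dots,s_d)$ of the vertex types. For a fixed ordering, $u=f_j(\tau_j)$ and $u'=f(\tau_{k+1}\setminus v_j)$ are functions on $\Omega$. They are constant on $J$-residues and $J'$-residues respectively, where
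\[
J=S\setminus\{s_0,\dots,s_j\},\qquad J'=\big(S\setminus\{s_0,\dots,s_{k+1}\}\big)\cup\{s_j\}.
\]
Put $I=J\cup J'=S\setminus\{s_0,\dots,s_{j-1}\}$. By Lemma~\ref{lem:mixing}, with $\lambda=Cq_0^{-1/2}$,
\[
\langle u,u'\rangle\le\langle P_Iu,P_Iu'\rangle+\lambda\|u\|_2\|u'\|_2 .
\]
The average of $P_Iu$ over the orderings that begin with $s_0,\dots,s_{j-1}$ is $f_{j-1}(\tau_{j-1})$, and the same is true of $P_Iu'$. All terms are non-negative, so both functions are at most $(d+1)!\,f_{j-1}(\tau_{j-1})$. The average of $\|u\|_2\|u'\|_2$ over all orderings is at most $\sqrt{e_je_k}\le\|\alpha\|$. Thus (\ref{eq:ej}) becomes
\[
e_j\le C\big(\|\delta\alpha\|+e_{j-1}+\lambda\|\alpha\|\big).
\]
Iterating from $j=k$ down to $j=0$ gives
\[
\|\alpha\|\le C\big(\|\delta\alpha\|+\|\alpha\|^2+\lambda\|\alpha\|\big).
\]
Choose $q_0$ and $\eta_2$ so that $C(\eta_2+\lambda)\le\frac12$ for this last constant $C$. Then $\|\alpha\|\le\eta_2$ implies $\|\alpha\|\le2C\|\delta\alpha\|$, and Lemma~\ref{lem:minimal} applies.
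\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
If all $q_s\ge q_0$, use Proposition~\ref{prop:large}. Otherwise, by (\ref{eq:thickness}), all $q_s$ are at most $\bar q=q_0^{3^d}$, and we use Corollary~\ref{cor:bounded}. Take $\eta=\min(\eta_1,\eta_2)$ and $K=\max(4K_1,K_2)$.
\end{proof}

\section{Sharpness and the last cofilling constant}\label{sec:last}

Theorem~\ref{thm:main} covers the whole range of dimension and thickness in which it can hold. For $d=1$ there are large $3$-regular graphs that map to $\R$ with bounded multiplicity. Among the quotients of thin buildings are finely triangulated flat tori, and these fold onto cubes with bounded multiplicity. The target cannot be replaced by $\R^{d+1}$, because a generic simplexwise affine map of a bounded degree $d$-complex to $\R^{d+1}$ covers each point a bounded number of times. We have not tried to optimize $c(d)$.

One related statement remains open. Lubotzky~\cite[Section 3]{Lu} conjectures that quotients of higher rank buildings are cosystolic expanders, which was the expected route to Theorem~\ref{thm:main}. Corollary~\ref{cor:syst} gives, at every thickness, all the inequalities this requires except the cofilling inequality for coboundaries of degree $d$. By part (3) of the corollary, that inequality is equivalent to the following assertion: there is $\epsilon>0$, independent of the quotient, such that every $\alpha\in C^{d-1}(X,\F_2)$ with $\|\delta\alpha\|\le\epsilon$ is within distance $\eta$ of a cocycle. We neither prove nor disprove this, and Theorem~\ref{thm:criterion} shows that topological overlap does not depend on it.

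\end{document}
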